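\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\S{{\mathbb S}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Partial regularity without monotonicity]{Partial regularity for stationary fractional systems without a monotonicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stationary solutions of nonlocal systems with critical growth, driven by an anisotropic operator of order $2s$ with a smooth homogeneous kernel. No monotonicity formula is available for these systems. For $s>1/2$ we prove that, for every such kernel and with no condition on the size of the solution, small energy in a single ball implies H\"older continuity. Hence the singular set has vanishing $\cH^{n-2s}$ measure. This applies to stationary harmonic maps into any closed manifold. We obtain the same result for maps into spheres when $s=1/2$, and under an explicit condition on the kernel when $s<1/2$. The threshold is sharp: for every $s<1/2$ the small energy estimate fails for some kernel and some target.
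\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interior regularity of maps $u:\R^n\to\R^d$, $n\geq2$, which solve
\begin{equation}\label{system}
-Lu=f\quad\text{in }\Omega,\qquad |f|\leq a\,\cB(u,u).
\end{equation}
Here $\Omega\subset\R^n$ is open, and
\begin{align*}
Lu(x)&=\mathrm{P.V.}\int_{\R^n}(u(y)-u(x))K(x-y)\,dy,\\
\cB(u,u)(x)&=\frac12\int_{\R^n}|u(x)-u(y)|^2K(x-y)\,dy.
\end{align*}
The kernel $K$ is even, positive and smooth in $\R^n\setminus\{0\}$, and homogeneous of degree $-n-2s$, with $s\in(0,1)$. The main examples are the critical points of the energy $\int\cB(u,u)$ among maps into a closed manifold. For radial $K$ these are the fractional harmonic maps introduced by F. Da Lio and T. Rivi\`ere \cite{DR}.

L. Caffarelli and G. D\'avila \cite{CD} studied such systems for general kernels, extending the second order theory of \cite{HW,W,C}. Their H\"older estimate requires a structural condition which limits the size of $a\|u\|_{L^\infty}$. Harmonic maps into the sphere violate this condition, and they can be singular. In that range one can only hope for partial regularity, and one needs more than the weak equation: already in the local case weak solutions can be discontinuous everywhere \cite{R}. The natural assumption is stationarity under deformations of the domain. Under it, classical harmonic maps are regular outside a set of zero $\cH^{n-2}$ measure, by the theorems of L. C. Evans \cite{E} and F. Bethuel \cite{B}.

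For the fractional Laplacian and sphere valued maps, the corresponding theory is due to V. Millot and Y. Sire \cite{MS} when $s=1/2$, and to V. Millot, M. Pegon and A. Schikorra \cite{MPS} for all $s$. In these works stationarity is used to get a monotonicity formula for the extension \cite{CS} of $u$. The formula transfers smallness of the energy from one ball to all smaller balls. It depends on the rotational symmetry of the kernel, and has no known counterpart for other kernels. K. Kim, S. Nowak and Y. Sire \cite{KNS} recently proved regularity of sphere valued maps for general kernels, but they have to assume that the energy is small in \emph{every} subball. They point to the lack of monotonicity as the reason. Such an assumption cannot be verified by a covering argument, so it gives no bound on the singular set.

We show that the monotonicity formula is not needed. If $s>1/2$, then for every kernel as above a stationary solution of \eqref{system} with small energy in one ball is H\"older continuous in a smaller ball. There is no restriction on $a$ or on the size of $u$, and $f$ need not have any algebraic structure. For $s=1/2$ we prove the same for harmonic maps into spheres. For $s<1/2$ the result holds under an explicit condition on the symbol of $L$, and we show by an example that it is false for general kernels.

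The proof replaces monotonicity at every point by a bound which holds at most points, where ``most'' refers to the energy measure. Stationarity says that a certain stress tensor is almost divergence free. When $s\geq1/2$, all averages of this tensor have rank at least $n-1$. An entropy inequality along the heat flow then shows that, after discarding an arbitrarily small part of the energy, each ball of radius $r$ carries energy at most $Cr^{n-1}$. This is better than the critical rate $r^{n-2s}$ if $s>1/2$, and equal to it if $s=1/2$.

Several ideas behind this argument come from elsewhere. The rank of averaged stresses appears in the atomic condition for anisotropic varifolds \cite{DDG}, where monotonicity is also missing \cite{A}; see \cite{DP} for Michael--Simon inequalities in that setting. Rank conditions control the dimension of divergence free measures by \cite{DPR,ADHR}. Quantitative bounds for such measures were obtained by martingale and heat flow methods in \cite{ASW,St}. The blow-up scheme follows \cite{E}, and the role of non-integer values of $2s$ is reminiscent of the use of Marstrand's theorem in \cite{MPS}.

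Section \ref{secdef} contains the definitions and the statements. In Section \ref{secharm} we collect the facts about harmonic maps that we need. The entropy estimate is proved in Section \ref{secentropy} and the regularity theorem in Section \ref{secproof}. Section \ref{secexample} contains the counterexample.

\section{Definitions and statement of the main results}\label{secdef}

Throughout, $K$ is a kernel as in the introduction. We consider measurable maps $u:\R^n\to\R^d$ with $\cB(u,u)\in L^1_{loc}(\Omega)$. They belong to $H^s_{loc}(\Omega)$, and $|u(y)|^2(1+|y|)^{-n-2s}$ is integrable. We write
\[
\cE(u,\varphi)=\frac12\iint(u(x)-u(y))\cdot(\varphi(x)-\varphi(y))K(x-y)\,dx\,dy .
\]
A \emph{test map} is a map in $H^s(\R^n)\cap L^\infty$ with compact support in $\Omega$.

\begin{definition}
The map $u$ is a weak solution of \eqref{system} if, for every test map $\varphi$,
\begin{equation}\label{weak}
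|\cE(u,\varphi)|\leq a\int_\Omega\cB(u,u)|\varphi| .
\end{equation}
\end{definition}

For a vector field $X\in C_c^\infty(\Omega;\R^n)$ we set
\[
Q_X(u)=\frac12\iint|u(x)-u(y)|^2\Big(\dv_x\big(X(x)K(x-y)\big)+\dv_y\big(X(y)K(x-y)\big)\Big)\,dx\,dy .
\]
This is the derivative of the energy when $u$ is transported by the flow of $X$. The expression in the large parentheses is bounded by $C\|DX\|_\infty K(x-y)$, so $Q_X$ is a bounded quadratic form on $H^s(\R^n)$. For smooth bounded $u$ we have $Q_X(u)=2\int(X\cdot\nabla u)\cdot Lu$.

\begin{definition}
The map $u$ is stationary in $\Omega$ if $Q_X(u)=0$ for all $X\in C_c^\infty(\Omega;\R^n)$.
\end{definition}

The scale invariant energy is
\[
\Theta(x,r)=r^{2s-n}\int_{B_r(x)}\cB(u,u).
\]
We have $-L=m(D)$, where
\begin{equation}\label{symbol}
m(\xi)=c_s\int_{\S^{n-1}}|\xi\cdot\theta|^{2s}K(\theta)\,d\theta .
\end{equation}
The symbol $m$ is homogeneous of degree $2s$, and it is positive and smooth away from the origin. The stress of a plane wave of frequency $\xi$ is the matrix
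\[
S(\xi)=m(\xi)I-\xi\otimes\nabla m(\xi),\qquad (\xi\otimes\eta)_{ij}=\xi_i\eta_j .
\]
We denote by $\cA_K$ the convex hull of $\{S(\xi)/m(\xi):\xi\neq0\}$. It is compact.

\begin{theorem}\label{main}
Let $u$ be a stationary weak solution of \eqref{system} in $\Omega$. Assume that one of the following holds.
\begin{itemize}
\item[(a)] $s>1/2$.
\item[(b)] $s=1/2$, and $u$ is a weakly $K$-harmonic map into $\S^{d-1}$.
\item[(c)] $s<1/2$, and every matrix in $\cA_K$ is invertible.
\end{itemize}
Then:
\begin{itemize}
\item[(i)] For each $\alpha\in(0,s)$ there are $\eps_0,C>0$, depending only on $n,d,s,K,a,\alpha$, such that if $B_r(x)\subset\Omega$ and $\Theta(x,r)\leq\eps_0$, then
\[
r^{2\alpha}[u]^2_{C^\alpha(B_{r/2}(x))}\leq C\,\Theta(x,r).
\]
\item[(ii)] There is a relatively closed set $\Sigma\subset\Omega$ with $\cH^{n-2s}(\Sigma)=0$ such that $u\in C^\alpha_{loc}(\Omega\setminus\Sigma)$ for all $\alpha<s$.
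\end{itemize}
\end{theorem}

Harmonic maps are defined in Section \ref{secharm}. They satisfy \eqref{weak}, so cases (a) and (c) cover stationary $K$-harmonic maps into every closed $C^2$ submanifold. The condition in (c) holds if $\{m\leq1\}$ is convex, and also if $K$ is close to a radial kernel; see Lemma \ref{rank}. It cannot be omitted.

\begin{theorem}\label{example}
Let $s<1/2$ and $n\geq2$. There are a kernel $K$, a smooth closed submanifold $\cN$ of some $\R^d$ and a smooth nonconstant $K$-harmonic map $U:\R^n\to\cN$ such that the maps $U_r=U(\cdot/r)$ satisfy
\[
\int_{B_1}\cB(U_r,U_r)\leq Cr^{1-2s},\qquad 0<r<1 .
\]
The maps $U_r$ are stationary, so statement {\rm(i)} of Theorem \ref{main} is false for this kernel.
\end{theorem}

We do not treat general targets when $s=1/2$, and we do not know whether statement (ii) fails for the kernel of Theorem \ref{example}.

Below, $A\lesssim B$ means $A\leq CB$, where $C$ depends only on the fixed data.

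\section{Fractional harmonic maps}\label{secharm}

Let $\cN\subset\R^d$ be a closed $C^2$ submanifold.

\begin{definition}
A map $u:\R^n\to\cN$ with $\cB(u,u)\in L^1_{loc}(\Omega)$ is weakly $K$-harmonic in $\Omega$ if $\cE(u,\varphi)=0$ for every test map with $\varphi(x)\in T_{u(x)}\cN$ almost everywhere.
\end{definition}

Such a map satisfies \eqref{weak}, with $a$ depending only on $\cN$. Indeed, let $\varphi^\perp(x)$ be the component of $\varphi(x)$ normal to $\cN$ at $u(x)$. Then $\varphi^\perp$ is a test map, and $|(u(x)-u(y))\cdot\varphi^\perp(x)|\lesssim|u(x)-u(y)|^2|\varphi(x)|$. Hence
\[
|\cE(u,\varphi)|=|\cE(u,\varphi^\perp)|=\Big|\iint(u(x)-u(y))\cdot\varphi^\perp(x)K(x-y)\Big|\lesssim\int\cB(u,u)|\varphi| .
\]

In case (b) we need test maps which are only in $BMO$. We use two known results, which we state for $s=1/2$. Write $dw=w(x)-w(y)$ and $\bar w=(w(x)+w(y))/2$.

The first is the fractional div-curl estimate of K. Mazowiecka and A. Schikorra \cite{MaS}, in the local form of \cite[Section 2.2]{MPS}. There is $r_0\in(0,1/2]$ with the following property. Let $F(x,y)$ be antisymmetric, and suppose that
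\[
\|F\|^2:=\int_{B_2}\int_{\R^n}\frac{|F|^2}{|x-y|^n}<\infty,\qquad
\iint\frac{F\,d\psi}{|x-y|^{n+s}}=0\quad\text{for all }\psi\in C_c^\infty(B_2).
\]
Then, for $\varphi\in C_c^\infty(B_{r_0})$,
\begin{equation}\label{divcurl}
\Big|\iint\frac{F\,dw\,\varphi(x)}{|x-y|^{n+s}}\Big|\lesssim\|F\|\Big(\int_{B_2}\cB(w,w)\Big)^{1/2}\big(\|\varphi\|_{BMO}+\|\varphi\|_{L^1}\big).
\end{equation}
The second is the interpolation inequality \cite{VS}
\begin{equation}\label{GN}
\iint\frac{|d\varphi|^4}{|x-y|^{n+1}}\lesssim\|\varphi\|_{BMO}^2\iint\frac{|d\varphi|^2}{|x-y|^{n+1}} .
\end{equation}

\begin{lemma}\label{sphere}
Let $s=1/2$, and let $u$ be weakly $K$-harmonic in $B_2$ with values in $\S^{d-1}$. Suppose that $\sigma^2:=\int_{B_2}\cB(u,u)\leq1$. Then
\[
|\cE(u,\varphi)|\lesssim\sigma^{3/2}\big(\|\varphi\|_{H^{1/2}}+\|\varphi\|_{BMO}\big)
\]
for every $\varphi\in H^{1/2}\cap BMO$ with compact support in $B_{r_0}$.
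\end{lemma}

\begin{proof}
By mollification we may assume that $\varphi$ is smooth. Put $\Omega^{ij}=\bar u^j\,du^i-\bar u^i\,du^j$. Testing with the tangent field $\psi(u^je_i-u^ie_j)$ gives the conservation law
\[
\iint\Omega^{ij}\,d\psi\,K=0
\]
for every scalar test function $\psi$. Since $|u|=1$, we have $\sum_j\Omega^{ij}\bar u^j=(1-|du|^2/4)\,du^i$. Taking $\psi=u^j\varphi^i$ and summing, we find
\[
2\cE(u,\varphi)=\frac14\iint|du|^2\,du\cdot d\varphi\,K-\sum_{i,j}\iint\Omega^{ij}\,du^j\,\varphi^i(x)K .
\]
For the first term use H\"older's inequality, the bound $|du|^4\leq4|du|^2$, and \eqref{GN}. For the second use \eqref{divcurl} with $F=\Omega^{ij}K(x-y)|x-y|^{n+s}$, which satisfies $\|F\|\lesssim\sigma$.
\end{proof}

\section{A substitute for the monotonicity formula}\label{secentropy}

We begin with the algebra of the stress.

\begin{lemma}\label{rank}
If $s\geq1/2$, every matrix in $\cA_K$ has rank at least $n-1$. If $s<1/2$, every matrix in $\cA_K$ is invertible provided that $\{m\leq1\}$ is convex, or that $\max_{\S^{n-1}}K/\min_{\S^{n-1}}K$ is close enough to $1$.
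\end{lemma}

\begin{proof}
Let $p=2s$. Suppose that $\|\xi\|=m(\xi)^{1/p}$ is a norm, and let $\xi^*$ be its gradient at $\xi$. The dual norm of $\xi^*$ is $1$. Every matrix in $\cA_K$ has the form $I-B$, where
\[
B=p\int\xi\otimes\xi^*\,d\pi(\xi)
\]
and $\pi$ is a probability measure on $\{\|\xi\|=1\}$. If $p<1$, then $B$ is a strict contraction for this norm, so $I-B$ is invertible.

If $p\geq1$, then \eqref{symbol} shows that $\|\cdot\|$ is a norm and that $(\R^n,\|\cdot\|)$ is isometric to a subspace of $L^p$. By a theorem of D. R. Lewis \cite{L}, every $k$-dimensional subspace of $L^p$ is the range of a projection of norm at most $k^{|1/p-1/2|}$. Suppose that $\ker(I-B)$ contains a two dimensional subspace, and let $P$ be such a projection onto it. Then $BP=P$, so
\[
2=\tr(BP)=p\int\xi^*\cdot P\xi\,d\pi\leq p\,2^{1/p-1/2}.
\]
The right hand side is strictly increasing on $[1,2]$ and equals $2$ at $p=2$. This is a contradiction.

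Finally, for a radial kernel $|\xi||\nabla m|/m=2s$. By \eqref{symbol} this ratio depends continuously on $K\in L^\infty(\S^{n-1})$. If it is less than $1$ everywhere, each $\xi\otimes\nabla m/m$ is a strict Euclidean contraction, and the last assertion follows.
\end{proof}

Let $P_t=e^{t\Delta}$. The divergence of a matrix field is taken row by row.

\begin{proposition}\label{entropy}
Let $\kappa\in\{0,1\}$, and let $\cA$ be a compact convex set of $n\times n$ matrices of rank at least $n-\kappa$. Let $\mu\geq0$ be an integrable function with compact support, and let $T$ be a matrix field with $T(x)\in\mu(x)\cA$ almost everywhere. Assume that
\begin{equation}\label{hyp}
\int\mu+\int_0^1\!\!\int\frac{|P_t\dv T|^2}{P_t\mu}\,dx\,dt\leq1 .
\end{equation}
For $\Lambda\geq2$ let $E_\Lambda$ be the set of points $x$ such that $\int_{B_r(x)}\mu\geq\Lambda r^{n-\kappa}$ for some $r>0$. Then
\[
\int_{E_\Lambda}\mu\leq\frac{C(n,\cA)}{\log\Lambda}.
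\]
\end{proposition}

\begin{proof}
We may assume that $\mu\not\equiv0$. Set
\[
M=P_t\mu,\qquad A=\frac{P_tT}{M},\qquad e=P_t\dv T,\qquad R=M|\nabla A|^2+\frac{|e|^2}M .
\]
By convexity, $A$ takes values in $\cA$. Since $\mu$ has compact support, $M$ has Gaussian decay, and the derivatives of $A$ and $\log M$ grow at most polynomially. This justifies the integrations by parts below for $t>0$.

\emph{Step 1. The error term.} A direct computation gives
\[
(\Delta-\partial_t)(M|A|^2)=2M|\nabla A|^2 .
\]
Integrating this identity and using \eqref{hyp}, we get
\begin{equation}\label{Rbound}
\int_0^1\!\!\int R\lesssim1 .
\end{equation}
Moreover $A\nabla M=e-M\dv A$, so
\begin{equation}\label{AgradM}
\frac{|A\nabla M|^2}M+|\nabla A|\,|A\nabla M|\lesssim R .
\end{equation}

\emph{Step 2. A pointwise inequality.} We construct a symmetric matrix field $\Pi$ and a vector field $V$ with
\begin{equation}\label{PiV}
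0\leq\Pi\leq I,\qquad\tr\Pi\leq\kappa,\qquad|V|\lesssim|\nabla A|,\qquad|\dv V|\lesssim|\nabla A|^2,
\end{equation}
and
\begin{equation}\label{PiV2}
\frac{|\nabla M|^2-\Pi\nabla M\cdot\nabla M}M+|(\dv\Pi-V)\cdot\nabla M|\lesssim R .
\end{equation}
If $\kappa=0$ take $\Pi=0$ and $V=0$, and use \eqref{AgradM}.

Let $\kappa=1$. The second smallest singular value is bounded below on $\cA$ by some $c>0$. Let $\chi=\chi(A)\in[0,1]$ be a smooth cutoff which equals $1$ when the smallest singular value of $A$ is at most $c/4$, and vanishes when it is at least $c/2$. Near the support of $\chi$ the smallest eigenvalue of $A^TA$ is simple. Let $\nu=\nu(A)$ be a corresponding unit eigenvector, and define
\[
\Pi=\chi\,\nu\otimes\nu,\qquad V=\chi\big(\nu\dv\nu-(\nu\cdot\nabla)\nu\big).
\]
These fields do not depend on the sign of $\nu$. The last bound in \eqref{PiV} follows from the identity
\[
\dv\big(\nu\dv\nu-(\nu\cdot\nabla)\nu\big)=(\dv\nu)^2-\tr\big((D\nu)^2\big).
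\]
For any vector $q$, the component of $q$ orthogonal to $\nu$ is bounded by $C|Aq|$. Where $\chi<1$, and on the support of $\nabla\chi$, we even have $|q|\lesssim|Aq|$. Now
\[
\dv\Pi-V=2\chi(\nu\cdot\nabla)\nu+(\nu\cdot\nabla\chi)\nu,
\]
and $(\nu\cdot\nabla)\nu$ is orthogonal to $\nu$. Hence \eqref{PiV2} follows from \eqref{AgradM}.

The function $\log M+|x|^2/4t$ is convex, being the logarithm of an integral of exponentials of linear functions. Thus $\Pi:D^2\log M\geq-\kappa/2t$. Since
\[
\frac{\Pi\nabla M\cdot\nabla M}M=\dv(\Pi\nabla M)-\dv\Pi\cdot\nabla M-M\,\Pi:D^2\log M,
\]
we conclude that
\begin{equation}\label{fisher}
\frac{|\nabla M|^2}M\leq\frac{\kappa M}{2t}+\dv(\Pi\nabla M)-V\cdot\nabla M+CR .
\end{equation}

\emph{Step 3. The entropy.} Let
\[
Z=t^{\kappa/2}M,\qquad\Phi=M\log(1+Z),\qquad w=\frac Z{1+Z},\qquad w_1=\frac Z{(1+Z)^2}.
\]
Then $\nabla w=w_1\nabla M/M$ and
\[
(\Delta-\partial_t)\Phi=(w+w_1)\frac{|\nabla M|^2}M-\frac{\kappa wM}{2t}.
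\]
For fixed $t$, let $G\in[0,M]$ be the primitive of $w$ with respect to $M$ which vanishes at $M=0$. We have
\begin{align*}
w\dv(\Pi\nabla M)&=\dv(w\Pi\nabla M)-w_1\frac{\Pi\nabla M\cdot\nabla M}M,\\
wV\cdot\nabla M&=\dv(GV)-G\dv V .
\end{align*}
Multiply \eqref{fisher} by $w$ and use these identities together with \eqref{PiV} and \eqref{PiV2}. The terms with $1/t$ cancel, and we obtain
\begin{equation}\label{key}
(\Delta-\partial_t)\Phi\leq\dv J+CR,\qquad J=w\Pi\nabla M-GV .
\end{equation}
Note that $|J|\lesssim|\nabla M|+M|\nabla A|$.

\emph{Step 4. Stopping.} For $x\in E_\Lambda$ let $r(x)<1$ be the largest radius with $\int_{B_r(x)}\mu\geq\Lambda r^{n-\kappa}$. By Vitali's lemma there are points $x_i$, with $r_i=r(x_i)$, such that the balls $B^i=B_{2r_i}(x_i)$ are disjoint and the balls $B_{10r_i}(x_i)$ cover $E_\Lambda$. Put $m_i=\Lambda r_i^{n-\kappa}$. By maximality, $m_i=\int_{B_{r_i}(x_i)}\mu$ and
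\begin{equation}\label{growth}
\int_{B_\rho(x_i)}\mu\leq m_i(\rho/r_i)^{n-\kappa}\qquad\text{for }\rho\geq r_i .
\end{equation}
It therefore suffices to show that $\sum m_i\lesssim1/\log\Lambda$ for every finite subfamily. Observe that $\sum m_i\leq1$.

Take cutoffs $0\leq\beta_i\leq1$ supported in $B^i$, equal to $1$ on $B_{r_i}(x_i)$, with $|D^k\beta_i|\lesssim r_i^{-k}$. Multiply \eqref{key} by the nonnegative function $1-\sum_i\beta_i(x)1_{\{t<r_i^2\}}$ and integrate over $\R^n\times(t_0,1)$, where $0<t_0<\min r_i^2$. The term at time $t_0$ has a good sign, and $\int\Phi(\cdot,1)\leq1$. With the notation
\[
I_i(\Phi)=\int\beta_i\Phi(\cdot,r_i^2)-\int_{t_0}^{r_i^2}\!\!\int\Delta\beta_i\,\Phi,
\]
we get from \eqref{Rbound} that
\begin{equation}\label{stop}
\sum_iI_i(\Phi)\leq C+\sum_i\int_0^{r_i^2}\!\!\int|\nabla\beta_i||J| .
\end{equation}

For $t\leq r_i^2$, the bound \eqref{growth} and the Gaussian decay of the heat kernel give
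\[
\int_{B^i}\big(M+\sqrt t\,|\nabla M|\big)\lesssim m_i,\qquad\sup_{B^i}M\lesssim t^{-n/2}m_i .
\]
Since $|\nabla\beta_i||J|\lesssim r_i^{-1}|\nabla M|+r_i^{-2}M+R$ on $B^i$, the right hand side of \eqref{stop} is bounded by a constant.

Next, on $B^i$ and for $t\leq r_i^2$, we have $(1+Z)/\Lambda\lesssim(r_i^2/t)^{n/2}$, and also
\[
\log\frac\Lambda{1+Z}\leq\log\frac{\Lambda r_i^{-\kappa}}M+\frac\kappa2\log\frac{r_i^2}t .
\]
Using $M\log(b/M)\leq b$, we deduce that
\[
|\Phi-M\log\Lambda|\lesssim M\big(1+\log(r_i^2/t)\big)+\Lambda r_i^{-\kappa}.
\]
Consequently $|I_i(\Phi)-I_i(M)\log\Lambda|\lesssim m_i$. Finally, $M$ solves the heat equation, so $I_i(M)=\int\beta_iM(\cdot,t_0)$. As $t_0\to0$ this tends to $\int\beta_i\mu\geq m_i$. Inserting these facts in \eqref{stop} yields $\log\Lambda\sum m_i\lesssim1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

We set $\kappa=1$ in cases (a) and (b), and $\kappa=0$ in case (c). By Lemma \ref{rank} and compactness, the matrices in a small closed convex neighborhood $\cA$ of $\cA_K$ have rank at least $n-\kappa$. We also put
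\[
\vartheta=s-\kappa/2 .
\]
Thus $\vartheta>0$ in cases (a) and (c), and $\vartheta=0$ in case (b).

The first two lemmas do not use the equation. In them we assume only that
\begin{equation}\label{normal}
u\text{ is stationary in }B_2,\qquad\int_{B_2}\big(\cB(u,u)+|u|^2\big)\leq1 .
\end{equation}
This implies $\int|u(y)|^2(1+|y|)^{-n-2s}dy\lesssim1$. Fix $\zeta_0\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$, and let $v=\zeta_0u$. Then $\|v\|_{H^s(\R^n)}\lesssim1$.

Choose a radial $\psi\in C_c^\infty$, supported in $\{1/2\leq|\xi|\leq2\}$, such that the functions $\psi_j=\psi(2^{-j}\cdot)$ satisfy $\sum_{j\in\Z}\psi_j^2=1$ away from the origin. Let $v_j=\psi_j(D)^2v$.

\begin{lemma}\label{stress}
Under \eqref{normal} there are $\bar\mu$ and $\bar T$ which, after division by a constant, satisfy the hypotheses of Proposition \ref{entropy}, and such that
\begin{equation}\label{dominate}
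\sum_{j\geq0}2^{2js}|v_j|^2\lesssim\bar\mu\qquad\text{in }B_{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Notation.} Let $k(x)=c(1+|x|)^{-n-3}$, with $\int k=1$, and let $k_\rho=\rho^nk(\rho\,\cdot)$. We will use that $k*k\lesssim k$ and $k(x+z)\leq(1+|z|)^{n+3}k(x)$. For a symbol $b(\xi,\eta)$ define
\[
[b](w)(x)=(2\pi)^{-n}\iint b(\xi,\eta)\,\hat w(\eta)\cdot\overline{\hat w(\xi)}\,e^{i(\eta-\xi)\cdot x}\,d\xi\,d\eta,
\]
so that $[1](w)=|w|^2$. If $b$ is supported in a product of two balls of radius $C\rho$ and $|\partial^\gamma b|\leq C_\gamma\rho^{-|\gamma|}$, then integration by parts in the kernel of $[b]$ gives
\begin{equation}\label{bilinear}
|[b](w)|\lesssim(k_\rho*|w|)^2\leq k_\rho*|w|^2 .
\end{equation}
Put $\mathsf f(\xi,\eta)=m(\xi)\eta-m(\eta)\xi$. When $|\eta-\xi|<|\xi|$ we can write
\[
\mathsf f(\xi,\eta)=\mathsf S(\xi,\eta)(\eta-\xi),\qquad
\mathsf S(\xi,\eta)=m(\xi)I-\xi\otimes\int_0^1\nabla m(\xi+\tau(\eta-\xi))\,d\tau .
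\]
Note that $\mathsf S(\xi,\xi)=S(\xi)$.

\emph{Step 2. Definition of the stress.} Let $\delta>0$ be small. Write $\psi^2$ as a finite sum of squares of real functions in $C_c^\infty$, each supported in a ball of radius $\delta$ centered in $\supp\psi$. Dilating by $2^j$, we get
\[
\psi_j^2=\sum_{\lambda\in\mathcal I_j}\chi_\lambda^2,\qquad\supp\chi_\lambda\subset B_{\rho_j}(\xi_\lambda),\qquad\rho_j=\delta2^j .
\]
For $j\geq0$ and $\lambda\in\mathcal I_j$ let $v_\lambda=\chi_\lambda(D)v$, and define
\begin{align*}
\mu_\lambda&=m(\xi_\lambda)\,k_{\rho_j}*|v_\lambda|^2,\\
T_\lambda&=S(\xi_\lambda)\,k_{\rho_j}*|v_\lambda|^2+\re\,[\mathsf S-S(\xi_\lambda)](v_\lambda).
\end{align*}
In the last term we may multiply the symbol by cutoffs adapted to $B_{2\rho_j}(\xi_\lambda)$. Then \eqref{bilinear} bounds this term by $C\delta\mu_\lambda$, with $C$ independent of $\delta$. We fix $\delta$ so small that $T_\lambda\in\mu_\lambda\cA$. From now on constants may depend on $\delta$.

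Pick any constant matrix $A_0\in\cA$ and set
\[
\mu=1+\sum_\lambda\mu_\lambda,\qquad T=A_0+\sum_\lambda T_\lambda .
\]
Then $T\in\mu\cA$ and $\int_{B_1}\mu\lesssim1$.

For $j\in\Z$ let $W_j=2^{js}(k_{2^j}*|v_j|^2)^{1/2}$. Since $v_j$ has frequencies of size $2^j$,
\begin{equation}\label{W}
2^{js}|v_j|+2^{j(s-1)}|\nabla v_j|+2^{-js}|Lv_j|\lesssim W_j .
\end{equation}
For $j\geq0$ we have $v_j=\sum_{\lambda\in\mathcal I_j}\chi_\lambda(D)v_\lambda$, whence $W_j^2\lesssim\sum_{\lambda\in\mathcal I_j}\mu_\lambda$. For $j<0$ we have $W_j\lesssim1$. In particular
\begin{equation}\label{Wmu}
\sum_{j\geq0}2^{2js}|v_j|^2\lesssim\mu,\qquad W_j^2\lesssim\mu\quad\text{for all }j\in\Z .
\end{equation}

\emph{Step 3. The divergence of $T$.} Let $\|F\|_\mu^2=\int_{B_1}|F|^2/\mu$. We call $F$ a \emph{remainder of order $j\geq0$ and size $c$} if
\[
\|F\|_\mu\leq2^jc\qquad\text{and}\qquad F=\sum_{|\gamma|\leq2}\partial^\gamma G_\gamma\ \text{ in }B_1,\quad\sum_\gamma\|G_\gamma\|_\mu\leq2^{-j}c .
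\]
Put $c_j=2^{-js}+\sum_{|l-j|\leq5}2^{ls}\|v_l\|_{L^2}$, so that $\sum_{j\geq0}c_j^2\lesssim1$. We claim that, as distributions in $B_1$,
\begin{equation}\label{claim}
\dv T=\sum_{j\geq0}F_j,\qquad F_j\text{ a remainder of order }j\text{ and size }Cc_j .
\end{equation}

We first express stationarity in terms of $v$. Let $X\in C_c^\infty(B_1;\R^n)$ and $\tilde u=u-v$. The map $\tilde u$ vanishes in $B_{3/2}$, and $\int\dv_x(X(x)K(x-y))\,dx=0$ for $y\notin B_{3/2}$. Expanding $Q_X(v+\tilde u)=0$ therefore gives
\[
Q_X(v)=2\int\sum_iv^i\dv(g^iX),\qquad g(x)=\int\tilde u(y)K(x-y)\,dy .
\]
All derivatives of $g$ are bounded in $B_1$. Let
\[
f_{jl}=-\nabla v_j\cdot Lv_l-\nabla v_l\cdot Lv_j=\big[\,i\,\mathsf f(\xi,\eta)\psi_j(\eta)^2\psi_l(\xi)^2\big](v),
\]
where the dot is the scalar product of $\R^d$. The integral $-\int f_{jl}\cdot X$ is the bilinear form of $Q_X$ evaluated at $(v_j,v_l)$. Since this form is bounded on $H^s$, we obtain
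\begin{equation}\label{force}
\sum_{j,l\in\Z}f_{jl}=2\,\nabla v\cdot g\qquad\text{in }B_1 .
\end{equation}
The sum is the limit of the sums over $j,l\leq N$. Individual terms with $|j-l|\leq3$ tend to zero as distributions when $j\to\infty$, so it can be grouped as below.

(1) \emph{The right hand side.} We have $\|\nabla v_j\|_{L^2}\lesssim2^{j(1-s)}$ and $\nabla v_j=\Delta(\Delta^{-1}\nabla v_j)$. As $\mu\geq1$ and $g$ is smooth, $\nabla v_j\cdot g$ is a remainder of order $j$ and size $C2^{-js}$ for $j\geq0$. The terms with $j<0$ add up to a bounded function, which is a remainder of order $0$.

(2) \emph{Distant frequencies.} For $j\geq0$ let $F=\sum_{l\leq j-4}(f_{jl}+f_{lj})$. By \eqref{W},
\[
|F|\lesssim2^jH,\qquad H=W_j\sum_{l\leq j-4}2^{-\min(s,1-s)(j-l)}W_l .
\]
The spectrum of $F$ lies in $\{2^{j-2}\leq|\xi|\leq2^{j+2}\}$, and $H(x+z)\leq(1+2^j|z|)^{n+3}H(x)$. Hence $|\Delta^{-1}F|\lesssim2^{-j}H$. By \eqref{Wmu}, $\|H\|_\mu\lesssim\|W_j\|_{L^2}\lesssim c_j$. So $F$ is a remainder of order $j$ and size $Cc_j$.

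(3) \emph{Neighboring frequencies.} For $j\geq0$ we have
\[
\sum_{|l-j|\leq3}f_{jl}-\sum_{\lambda\in\mathcal I_j}\dv\re\,[\mathsf S](v_\lambda)=\re\,[b_j](v),
\]
where
\[
b_j=i\,\mathsf f(\xi,\eta)\Big(\psi_j(\eta)^2\sum_{|l-j|\leq3}\psi_l(\xi)^2-\sum_{\lambda\in\mathcal I_j}\chi_\lambda(\xi)\chi_\lambda(\eta)\Big).
\]
Both factors vanish when $\xi=\eta$. Moreover $b_j=2^{j(1+2s)}b_0(2^{-j}\cdot)$ with $b_0\in C_c^\infty$. By Taylor's formula, $b_0=\sum_{|\gamma|=2}(\eta-\xi)^\gamma b^\gamma$ with $b^\gamma\in C_c^\infty$. In $[b_j](v)$ we may replace $v$ by $\sum_{|l-j|\leq5}v_l$. Put $H=\sum_{|l-j|\leq5}W_l^2$. Then \eqref{bilinear} gives $|[b_j](v)|\lesssim2^jH$, and shows that $[b_j](v)$ is a sum of second derivatives of functions bounded by $C2^{-j}H$. Again $\|H\|_\mu\lesssim c_j$.

(4) \emph{Low frequencies.} The terms $f_{jl}$ not counted in (2) or (3) have $j,l\leq2$. By \eqref{W} their sum is a bounded function.

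(5) \emph{Smoothing.} It remains to consider, for $\lambda\in\mathcal I_j$ and $\rho=\rho_j$,
\[
F=\dv\re\,[\mathsf S](v_\lambda)-\dv T_\lambda=S(\xi_\lambda)\nabla\big(|v_\lambda|^2-k_\rho*|v_\lambda|^2\big).
\]
By \eqref{bilinear}, $|F|\lesssim2^j\mu_\lambda$, so $\|F\|_\mu\lesssim2^jc_j$. The radial vector field
\[
\mathbf k(x)=\frac x{|\S^{n-1}||x|^n}\int_{|y|>|x|}k
\]
satisfies $\dv\mathbf k=\delta_0-k$ and $|\mathbf k|*k\lesssim\tilde k:=(1+|x|)^{-n-2}$. Since $|v_\lambda|^2\lesssim k_\rho*|v_\lambda|^2$, it follows that $F$ is a sum of second derivatives of functions $G$ with $|G|\lesssim2^{j(2s-1)}\tilde k_\rho*|v_\lambda|^2$. By the Cauchy--Schwarz inequality,
\[
|G|^2\lesssim2^{j(2s-2)}\mu_\lambda\cdot(\tilde k^2/k)_\rho*|v_\lambda|^2 .
\]
The function $\tilde k^2/k$ is integrable, so $\|G\|_\mu\lesssim2^{-j}c_j$.

Combining (1)--(5) with \eqref{force} proves \eqref{claim}.

\emph{Step 4. Localization.} Let $0\leq\zeta\in C_c^\infty(B_1)$ equal $1$ on $B_{3/4}$, and put $\bar\mu=\zeta^4\mu$ and $\bar T=\zeta^4T$. Then \eqref{dominate} follows from \eqref{Wmu}. If $|F|\lesssim\zeta^2|G|$, the Cauchy--Schwarz inequality in the convolution gives
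\[
\int\frac{|\partial^\gamma P_tF|^2}{P_t\bar\mu}\lesssim t^{-|\gamma|}\|G\|_\mu^2 .
\]
Now $\dv\bar T=T\nabla\zeta^4+\sum_j\zeta^4F_j$, and the derivatives of $\zeta^4$ up to order two are bounded by $C\zeta^2$. Using Leibniz' rule and the two descriptions of each remainder, we find for $t\leq1$
\[
\Big(\int\frac{|P_t\dv\bar T|^2}{P_t\bar\mu}\Big)^{1/2}\lesssim1+\sum_{j\geq0}c_j\min\{2^j,2^{-j}t^{-1}\}.
\]
For $4^{-l-1}\leq t\leq4^{-l}$ the sum is at most $C2^l\sum_j2^{-|j-l|}c_j$. By Young's inequality the integral of its square over $(0,1)$ is at most $C\sum c_j^2\lesssim1$. This gives \eqref{hyp} up to a constant.
\end{proof}

The next lemma is the form in which stationarity will be used.

\begin{lemma}\label{split}
For each $\eps>0$ there is $C_\eps$ with the following property. If $u$ satisfies \eqref{normal}, then $v=h+b$, where $\|b\|_{H^s(\R^n)}\leq\eps$ and
\begin{equation}\label{campanato}
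\frac1{|B_r|}\int_{B_r(x)}|h-h_{B_r(x)}|\leq C_\eps r^\vartheta\qquad\text{for }x\in B_{1/2},\ r\leq1/8 .
\end{equation}
Here $h_B$ denotes the mean value of $h$ on $B$.
\end{lemma}

\begin{proof}
By Lemma \ref{stress} and Proposition \ref{entropy}, for each large $\Lambda$ there is a set $E\subset B_{3/4}$ such that
\[
\int_E\bar\mu\lesssim\frac1{\log\Lambda},\qquad\int_{B_r(x)}\bar\mu\lesssim\Lambda r^{n-\kappa}\quad\text{for all }x\in B_{3/4}\setminus E,\ r>0 .
\]
Let $\tilde\psi$ be a smooth radial function supported in an annulus and equal to $1$ on $\supp\psi$, and let $\tilde\psi_j=\tilde\psi(2^{-j}\cdot)$. Define
\[
b=\sum_{j\geq0}\tilde\psi_j(D)(1_Ev_j).
\]
By \eqref{dominate}, $\|b\|_{H^s}^2\lesssim\sum_j2^{2js}\int_E|v_j|^2\lesssim1/\log\Lambda$. We fix $\Lambda$ so that $\|b\|_{H^s}\leq\eps$.

With $g_j=1_{B_{3/4}\setminus E}\,v_j$, we have
\[
h=v-b=\sum_{j<0}v_j+\sum_{j\geq0}\tilde\psi_j(D)\big(1_{\R^n\setminus B_{3/4}}v_j\big)+\sum_{j\geq0}\tilde\psi_j(D)g_j .
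\]
The first two sums have bounded gradients in $B_{5/8}$, the second because the kernel of $\tilde\psi_j(D)$ decays rapidly. A ball of radius $r$ which meets $B_{3/4}\setminus E$ lies in a ball of radius $2r$ centered in that set. Hence \eqref{dominate} gives
\[
\int_{B_r(z)}|g_j|^2\lesssim\Lambda2^{-2js}r^{n-\kappa}\qquad\text{for all }z\in\R^n,\ r>0 .
\]
Convolving with the kernel of $\tilde\psi_j(D)$, we get
\[
\|\nabla\tilde\psi_j(D)g_j\|_\infty\lesssim\sqrt\Lambda\,2^{j(1-\vartheta)},\qquad
\|\tilde\psi_j(D)g_j\|_{L^2(B_r(x))}\lesssim\sqrt\Lambda\,2^{-js}r^{(n-\kappa)/2}.
\]
Sum the first bound over $2^j\leq1/r$ and the second over $2^j>1/r$. This gives \eqref{campanato}.
\end{proof}

We now bring in the equation.

\begin{lemma}\label{decay}
There is $C_0$ with the following property. For each $\theta\in(0,r_0/4)$ there is $\eps_1>0$ such that, if $u$ is as in Theorem \ref{main}, $B_2\subset\Omega$ and $\Theta(0,2)\leq\eps_1$, then
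\[
\Theta(0,\theta)\leq C_0\theta^{2s}\Theta(0,2).
\]
\end{lemma}

\begin{proof}
Let $u_\ell$ be a sequence of such maps with $0<\sigma_\ell^2=\int_{B_2}\cB(u_\ell,u_\ell)\to0$, and let
\[
w_\ell=\frac{u_\ell-(u_\ell)_{B_2}}{\sigma_\ell}.
\]
Arguing by contradiction, it suffices to show that along a subsequence
\begin{equation}\label{goal}
\limsup_{\ell\to\infty}\int_{B_\theta}\cB(w_\ell,w_\ell)\leq C\theta^n,
\end{equation}
with $C$ independent of $\theta$ and of the sequence.

By the Poincar\'e inequality, a fixed multiple of $w_\ell$ satisfies \eqref{normal}. After passing to a subsequence, $w_\ell\to w$ weakly in $H^s(B_2)$, strongly in $L^2(B_2)$, and weakly in $L^2((1+|y|)^{-n-2s}dy)$. By \eqref{weak},
\begin{equation}\label{smallf}
|\cE(w_\ell,\varphi)|\leq a\sigma_\ell\|\varphi\|_\infty
\end{equation}
for test maps in $B_2$. Thus $Lw=0$ in $B_2$. It follows that $L(\zeta_0w)$ is smooth in $B_{5/4}$, with bounded derivatives. Since $m$ is elliptic, $w$ is smooth there, and $\|w\|_{C^1(B_1)}\leq C$.

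We claim that $z_\ell=w_\ell-w$ tends to zero strongly in $H^s(B_{r_0/2})$. Let $\omega\in C_c^\infty(B_{r_0})$ equal $1$ on $B_{r_0/2}$. We have
\[
\cE(\omega z_\ell,\omega z_\ell)=\cE(z_\ell,\omega^2z_\ell)+\frac12\iint(\omega(x)-\omega(y))^2z_\ell(x)\cdot z_\ell(y)K(x-y).
\]
The last term tends to zero, because $z_\ell\to0$ in $L^2(B_2)$ and $z_\ell$ is bounded in the weighted space. Also $\cE(w,\omega^2z_\ell)=0$. So we must show that $\cE(w_\ell,\omega^2z_\ell)\to0$.

Given $\eps>0$, Lemma \ref{split} yields $\zeta_0w_\ell=h_\ell+b_\ell$, with $\|b_\ell\|_{H^s}\leq\eps$ and with $h_\ell$ satisfying \eqref{campanato} uniformly in $\ell$. Write
\[
\omega^2z_\ell=\varphi_\ell+\omega^2b_\ell,\qquad\varphi_\ell=\omega^2(h_\ell-w).
\]
We have $|\cE(w_\ell,\omega^2b_\ell)|\leq C\eps$, and $\varphi_\ell$ is bounded in $H^s$.

In cases (a) and (c) we have $\vartheta>0$. By Campanato's theorem $\varphi_\ell$ is bounded in $L^\infty$, so $\cE(w_\ell,\varphi_\ell)\to0$ by \eqref{smallf}. In case (b), $\varphi_\ell$ is bounded in $BMO(\R^n)$, and Lemma \ref{sphere} gives $|\cE(w_\ell,\varphi_\ell)|\leq C_\eps\sigma_\ell^{1/2}\to0$. As $\eps$ is arbitrary, the claim follows.

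By the claim, the contribution of the pairs $(x,y)\in B_\theta\times B_{r_0/2}$ to the integral in \eqref{goal} converges to the same quantity for $w$. This is at most $C\theta^n$, since $w$ is Lipschitz. The pairs with $y\notin B_{r_0/2}$ contribute at most $C\int_{B_\theta}|w_\ell|^2+C\theta^n$, whose limit is also at most $C\theta^n$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypotheses are invariant under translations and dilations. Given $\alpha<s$, choose $\theta$ with $C_0\theta^{2s}\leq(\theta/2)^{2\alpha}$. If $y\in B_{r/2}(x)$, then $\Theta(y,r/2)\leq2^{n-2s}\Theta(x,r)$. Hence, for small $\eps_0$, we can iterate Lemma \ref{decay} at $y$ and obtain
\begin{equation}\label{morrey}
\Theta(y,\rho)\lesssim(\rho/r)^{2\alpha}\Theta(x,r),\qquad y\in B_{r/2}(x),\ \rho\leq r/2 .
\end{equation}
By the Poincar\'e inequality, $\Theta(y,\rho)$ controls the mean square oscillation of $u$ in $B_\rho(y)$. Campanato's theorem now gives (i).

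Let $\Sigma=\{x\in\Omega:\liminf_{r\to0}\Theta(x,r)>0\}$. By \eqref{morrey} the set $\Omega\setminus\Sigma$ is open, and by (i) the map $u$ is locally $C^\alpha$ there for all $\alpha<s$. Since $\cB(u,u)\in L^1_{loc}(\Omega)$, the standard density lemma for integrable functions shows that $\Theta(x,r)\to0$ at $\cH^{n-2s}$-almost every $x$. This proves (ii).
\end{proof}

\section{A counterexample when $s<1/2$}\label{secexample}

We prove Theorem \ref{example}. The solution is a sheet: it is periodic in $x_1$, decays in $t=x_n$, and does not depend on the other variables. We first construct a smooth map with $\nabla U\cdot LU=0$, and then build a target around its image.

\emph{Step 1. The kernel.} Take $K$ even in $x_n$, so that $g(\tau)=m(e_1+\tau e_n)$ is even. By letting $K|_{\S^{n-1}}$ concentrate at the four directions $\pm e_1\pm e_n$, we can make $g$ locally uniformly close to
\[
g_0(\tau)=|1+\tau|^{2s}+|1-\tau|^{2s}.
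\]
Since $2s<1$, we have $g_0(\tau)/\tau>g_0(1)$ for $\tau$ slightly larger than $1$. We fix $K$ so that $g(\tau)/\tau$ is not nonincreasing on $(0,\infty)$. As $g(0)>0$,
\begin{equation}\label{signs}
g(\tau)-\tau g'(\tau)\quad\text{takes both signs.}
\end{equation}

For an integer $\ell\geq0$ and a real function $f$, consider the $\R^2$-valued map $f(t)e^{i\ell x_1}$. The operator $-L$ sends it to $(m_\ell f)(t)e^{i\ell x_1}$, where $m_\ell$ is the multiplier with even symbol $m(\ell e_1+\tau e_n)$. If $U$ has finitely many components $f_je^{i\ell_jx_1}$, then $\partial_1U\cdot LU=0$ automatically, and
\[
-\partial_tU\cdot LU=\sum_jF_{\ell_j}[f_j],\qquad F_\ell[f]:=f'\,m_\ell f .
\]
Each $F_\ell[f]$ has integral zero.

Let $I=[0,1]$, and let $\cC$ be the convex cone generated by the functions $F_\ell[f]$ with $f\in C_c^\infty(0,1)$. We claim that the $H^1$ closure of $\cC$ contains every $F\in C_c^\infty(0,1)$ with $\int F=0$. Let $f_1+if_2=\phi(t)e^{i\ell\tau t}$, with $\phi\in C_c^\infty(0,1)$ real. Expanding the symbol $g(\tau+\cdot/\ell)$ to first order, we find that
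\[
\ell^{-2s}\big(F_\ell[f_1]+F_\ell[f_2]\big)\longrightarrow\big(g(\tau)-\tau g'(\tau)\big)\phi\phi'\quad\text{in }H^1
\]
as $\ell\to\infty$. By \eqref{signs} the closure of $\cC$ contains $\pm(\phi^2)'$. The primitive of $F$ is a difference of two such squares, and the claim follows.

\emph{Step 2. An embedded cylinder.} Let $G$ be the kernel of $m_1^{-1}$. Its symbol $1/g$ is classical and elliptic of order $-2s$. So $G$ is smooth away from $0$, decays rapidly, and behaves like $c|t|^{2s-1}$ near $0$, with $c\neq0$. For $t\in I$ and $t'\neq t$, the functions
\[
y\mapsto G(t-y),\qquad y\mapsto G'(t-y),\qquad y\mapsto G(t-y)\pm G(t'-y)
\]
are unbounded near $y=t$, so they do not vanish identically on $(0,1)\setminus\{t\}$.

By compactness there is therefore $\boldsymbol\rho\in C_c^\infty((0,1);\R^q)$ such that $\mathbf f=G*\boldsymbol\rho$ satisfies $\mathbf f\neq0$ and $\mathbf f'\neq0$ on $I$. This implies $\mathbf f(t')\neq\pm\mathbf f(t)$ for $t\in I$ whenever $t'\neq t$ is close to $t$ or $|t'|$ is large. The remaining pairs $(t,t')$ form a relatively compact set away from the diagonal. After adding finitely many components to $\boldsymbol\rho$, the inequality holds for all $t\in I$ and $t'\neq t$.

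Put $v=\mathbf f(t)e^{ix_1}\in\R^{2q}$. Then $-Lv=\boldsymbol\rho(t)e^{ix_1}$. The map $v$ embeds $J\times\S^1$ for some open interval $J\supset I$, and $v(I\times\S^1)$ is at positive distance from $v((\R\setminus J)\times\S^1)$.

\emph{Step 3. Balancing the forces.} Choose nonzero functions $0\leq b_1,b_2\in C_c^\infty(0,1)$ with disjoint supports. Since $m_0b_i<0$ outside $\supp b_i$, there are smooth $\chi_i$ with $\sum_i\chi_i\,m_0b_i=1$ on $I$. Fix $\varrho\in C_c^\infty(0,1)$ with integral $1$. Let
\[
Y=\Big\{z\in H^1(\R):\ \supp z\subset I,\ \int z=0,\ \|z\|_{H^1}\leq\eps\Big\}.
\]
This set is convex, and compact in $L^2$. For $z\in Y$ let $\delta_i$ be the function supported in $I$ with $\delta_i'=\chi_iz-(\int\chi_iz)\varrho$. Then
\begin{equation}\label{total}
\mathbf f'\cdot\boldsymbol\rho+\sum_iF_0[b_i+\delta_i]=F_*+z+\cK z+\sum_iF_0[\delta_i],
\end{equation}
where
\[
F_*=\mathbf f'\cdot\boldsymbol\rho+\sum_iF_0[b_i],\qquad
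\cK z=\sum_i\Big(b_i'\,m_0\delta_i-\Big(\int\chi_iz\Big)\varrho\,m_0b_i\Big).
\]
The functions $F_*$ and $\cK z$ have integral zero, and are supported in a fixed compact subset of $(0,1)$. The maps $z\mapsto m_0\delta_i$ gain $1-2s>0$ derivatives. Hence $\|F_0[\delta_i]\|_{H^1}\lesssim\eps^2$, and $\cK$ is continuous from $Y$, with the $L^2$ topology, to $H^1$.

By Step 1, the compact set $-F_*-\cK(Y)$ is covered by finitely many open $H^1$ balls of radius $\eps/2$ centered in $\cC$. A partition of unity gives a continuous map $\mathcal F:Y\to H^1$, with values in the convex hull of their centers, such that $\|F_*+\cK z+\mathcal F(z)\|_{H^1}\leq\eps/2$. For small $\eps$ the map
\[
z\mapsto-\Big(F_*+\cK z+\mathcal F(z)+\sum_iF_0[\delta_i]\Big)
\]
sends $Y$ to itself, and it is continuous in $L^2$. By Schauder's theorem it has a fixed point $z$.

This fixed point is smooth. Indeed, the equation can be written as
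\[
\Big(1+\sum_i\chi_i\,m_0\delta_i\Big)z=\sum_i\Big(\int\chi_iz\Big)\varrho\,m_0\delta_i-F_*-\cK z-\mathcal F(z),
\]
and the first factor is at least $1/2$ on $I$ if $\eps$ is small. So $z\in H^r$ implies $z\in H^{r+1-2s}$ for every $r\geq1$.

Write $\mathcal F(z)=\sum_jF_{\ell_j}[f_j]$, with $f_j\in C_c^\infty(0,1)$. Let $w$ be the map with components $b_i+\delta_i$ and $f_je^{i\ell_jx_1}$. It is smooth, and it vanishes for $t\notin I$. For small $\eps$ we have $Lw\neq0$ on $I\times\S^1$, because $(m_0b_1,m_0b_2)\neq0$ on $I$. By \eqref{total},
\begin{equation}\label{balance}
\nabla v\cdot Lv+\nabla w\cdot Lw=0 .
\end{equation}

\emph{Step 4. The target.} Take a thin tubular neighborhood of the embedded cylinder. For $p\in I\times\S^1$ and a small vector $\nu$ normal to the cylinder at $v(p)$, set
\[
\Gamma(v(p)+\nu)=\eta(|\nu|)\Big(w(p)-\big(\nu\cdot Lv(p)\big)\frac{Lw(p)}{|Lw(p)|^2}\Big),
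\]
where $\eta$ is a cutoff with small support, equal to $1$ near $0$. Extend $\Gamma$ by zero to $\R^{2q}$. It is smooth, since $w$ and $Lv$ vanish to infinite order on $\partial I\times\S^1$. By Step 2, if the tube is thin enough then $\Gamma(v)=w$ everywhere, and $D\Gamma(v)=0$ for $t\notin I$. We claim that
\begin{equation}\label{EL}
Lv+D\Gamma(v)^TLw=0 .
\end{equation}
For $t\notin I$ both terms vanish. For $t\in I$, the components of \eqref{EL} tangent to the cylinder vanish by \eqref{balance}, and the normal components vanish by the definition of $\Gamma$.

Let $\cN_0\subset\R^{2q}\times\R$ be a smooth closed convex hypersurface which contains $B_R\times\{0\}$, where $R>\sup|v|$. Define
\[
\cN=\{(y,y',\Gamma(y)):(y,y')\in\cN_0\},\qquad U=(v,0,w).
\]
Then $U$ is a smooth nonconstant map into the closed manifold $\cN$, and \eqref{EL} says that $LU\perp T_U\cN$. So $U$ is $K$-harmonic, and it is stationary by \eqref{balance}.

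Finally, $U$ and $\nabla U$ decay rapidly in $t$, so $\cB(U,U)\lesssim(1+|t|)^{-1-2s}$. Therefore
\[
\int_{B_1}\cB(U_r,U_r)=r^{-2s}\int_{B_1}\cB(U,U)(x/r)\,dx\lesssim r^{1-2s}.
\]
The energy of $U_r$ in $B_1$ thus tends to zero, while its oscillation in $B_{Cr}$ is a fixed positive number. This proves Theorem \ref{example}. \qed

\end{document}
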